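# Unique asymptotics of steady Ricci solitons and ancient ovals in all dimensions, without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the sharp asymptotics of every noncollapsed steady gradient Ricci soliton with nonnegative curvature operator and positive Ricci curvature whose tangent flow at infinity is $S^m\times\mathbb R^k$, for all $m,k\ge2$. No symmetry, curvature decay or critical point is assumed. The level sets $\{f=s\}$, rescaled by $\sqrt{s\log s}$, converge to the Euclidean $(k-1)$-ball of radius $2$, and their maximal scalar curvature is $(1+o(1))\log s/s$. We prove the analogous result for compact $\kappa$-solutions.

## 1. Results

Let $m\ge2$, $k\ge1$ and $n=m+k$. A *$\kappa$-solution* is a complete nonflat ancient Ricci flow $(M^n,g(t))_{t\le0}$ that has bounded nonnegative curvature operator and is $\kappa$-noncollapsed on all scales. It has *type $(m,k)$* if its asymptotic shrinker is
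$$\mathcal C=\big(S^m\times\mathbb R^k,\ 2(m-1)|t|\,g_{S^m}+|dz|^2\big)_{t<0}.$$
Equivalently, $\mathcal C$ is its tangent flow at infinity [CMZ]. The condition does not depend on the blow-down sequence [BL, Theorem 1.10].

A *model* is either a time translate of $\mathcal C$ (a *cylinder*) or a rescaling of $\mathrm{Bry}^{m+1}\times\mathbb R^{k-1}$, where $\mathrm{Bry}$ is the Bryant soliton. Steady solitons are normalized by $\operatorname{Ric}=\nabla^2f$ and $R+|\nabla f|^2=1$, and $\Sigma_s=\{f=s\}$.

### Previous results

* Ma, Mahmoudian and Šešum [MMS] found the asymptotics of $\Sigma_s$ for type $(2,2)$. They assumed $O(3)$-symmetry, a critical point of $f$, and $R=O(\mathrm{dist}^{-\eta})$ with $\eta>1/3$.
* In dimension four, Deng [De] and Fang [F1, F2] have since removed these hypotheses and classified the solitons. See also Han–Hebbar–Šešum [HHS].
* In higher dimensions, Xiao [X] treats type $(n-2,2)$ with $O(n-1)$-symmetry and a critical point. He proves $\max_{\Sigma_s}R\asymp\log s/s$ and $c\sqrt{s\log s}\le\operatorname{diam}\Sigma_s\le(4+o(1))\sqrt{s\log s}$, and announces the removal of both hypotheses for $k=2$. He asks whether the curvature bounds hold for $O(m+1)$-symmetric solitons with general $k$ [X, Question 1.6].
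* For every $(m,k)$, Bamler and Lai [BL] give expansions near the centre of the cylinder and classify $\kappa$-solutions with dominant linear mode.
* For compact $\kappa$-solutions, sharp asymptotics are known for $k=1$ [ABDS, BDNS, He] and under a symmetry assumption by a product of two rotation groups [DDSZ].

### New results

**Theorem A.** *Let $(M,g,f)$ be a steady gradient soliton with $\operatorname{Ric}>0$ whose flow is a $\kappa$-solution of type $(m,k)$, $k\ge2$. Then $f$ is proper and has a unique critical point. There are $1$-Lipschitz maps $z:\Sigma_s\to\mathbb R^{k-1}$ such that, as $s\to\infty$:*

*(a) $z/\sqrt{s\log s}$ is an $o(1)$-Gromov–Hausdorff approximation from $(\Sigma_s,g/(s\log s))$ to the Euclidean ball of radius $2$. In particular $\operatorname{diam}\Sigma_s=(4+o(1))\sqrt{s\log s}$.*

*(b) Uniformly on $\Sigma_s$,*
$$\frac m{2R}=s-(1+o(1))\frac{|z|^2}{4\log s}+O\Big(\frac s{\log s}\Big).$$

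*(c) $\max_{\Sigma_s}R=(1+o(1))\log s/s$. Along points with $sR/\log s\to0$, the curvature rescalings converge to $S^m\times\mathbb R^k$. Along points with $sR/\log s\ge c>0$, the metrics $\frac{\log s}{s}g$ subconverge to $\mathrm{Bry}^{m+1}\times\mathbb R^{k-1}$ with tip curvature $1$.*

*Consequently, if $d$ is the distance from a fixed point, then $(\frac m2-o(1))/d\le R\le(1+o(1))\log d/d$. Both constants are sharp, and the asymptotic cone is a ray.*

The symmetric metrics in [MMS] and [X] are warped products over a $k$-dimensional base. For $k\le3$, their curvature operator is nonnegative as soon as $\sec\ge0$. So Theorem A covers the solitons of both papers. It answers Xiao's question as posed for $k=3$, and for all $k$ when the curvature operator is nonnegative. We do not claim symmetry or uniqueness of the solitons.

Theorem A follows from a result on general ancient flows.

**Theorem B.** *Let $(M,g(t))$ be a $\kappa$-solution of type $(m,k)$ that is not a model. There are an ancient solution $u:M\times(-\infty,0]\to\mathbb R^k$ of the heat equation, proper and $1$-Lipschitz at each time, and an orthogonal projection $\Pi$ of $\mathbb R^k$ of rank $r\ge1$, with the following properties. Put $L=\log\tau$. For each fixed $A$, statements (a)–(c) hold at time $-\tau\to-\infty$, uniformly on $\{|u|\le A\sqrt{\tau L}\}$.*

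*(a) $d(x,x')=|u(x)-u(x')|+o(\sqrt{\tau L})$, and the image of $u/\sqrt{\tau L}$ converges to $\{|\Pi\xi|\le2,\ |\xi|\le A\}$.*

*(b) $\dfrac m{2R}=\tau-\dfrac{|\Pi u|^2}{4L}+o\Big(\dfrac{|u|^2}L\Big)+O\Big(\dfrac\tau L\Big).$*

*(c) Along points with $\tau R/L\to0$, the curvature rescalings converge to a cylinder. Along points with $\tau R/L\ge c>0$, the metrics $\frac L\tau g$ subconverge to $\mathrm{Bry}^{m+1}\times\mathbb R^{k-1}$ with tip curvature $1$. Every $\xi$ with $|\Pi\xi|=2$ and $|\xi|<A$ is the limit of $u/\sqrt{\tau L}$ along points of the second kind.*

*(d) If $M$ is compact, then $r=k$. If $(M,g(0))$ contains no line, then $r\ge k-1$.*

**Corollary C.** *For every compact $\kappa$-solution of type $(m,k)$, the spaces $(M,g(-\tau)/(\tau\log\tau))$ converge to the Euclidean $k$-ball of radius $2$, and $\max R(\cdot,-\tau)=(1+o(1))\log\tau/\tau$.*

### Method and credits

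We follow the linear and quadratic modes along the conjugate heat flow from every point, using the Hessians of $u$ in place of a gauge. The resulting ODE is a first-order version of the one in [BL]. The use of the Lichnerowicz equation follows Brendle [Br], and Lemma 2.2 extends the Anderson–Chow estimate [AC]. Statement (d) is a Ricci flow analogue of results for mean curvature flow [CH, BL2].

Beyond the standard theory recalled in Section 2, we use the following result.

**Theorem BL** [BL, Theorems 1.1 and 1.4]. *A $\kappa$-solution of type $(m,k)$ is a model or has dominant quadratic mode. In the second case, in suitable coordinates and in $C^\infty_{\rm loc}$, the metric $\tau^{-1}g(-\tau)$ differs from the cylinder by the sum of three terms: $g_{S^m}$ times a quadratic Hermite polynomial in $z$ of size $\asymp1/\log\tau$; a constant tensor on $\mathbb R^k$ of size $O(1/\log\tau)$; and $o(1/\log\tau)$.*

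In particular, the solution is a model if $\tau^{3/2}|\nabla\mathrm{Rm}|=o(1/\log\tau)$ on compact subsets of the blow-down.

## 2. Preliminaries

Write $\Box=\partial_t-\Delta$, acting on tensors in Uhlenbeck's gauge. A function $v$ is *caloric* if $\Box v=0$. A *solution* is a symmetric $2$-tensor with $\Box h=2\mathrm{Rm}(h)$, where $\mathrm{Rm}(h)_{ij}=R_{ikjl}h_{kl}$. Both $\operatorname{Ric}$ and the Hessians of caloric functions are solutions. Put
$$\rho=R^{-1/2},\qquad H=\frac m{2R},\qquad W[h]=\frac{|h|}R .$$
On $\mathcal C$ we have $H=|t|$. Constants may depend on the flow, and we pass to subsequences freely.

For $p=(x,t)$ and $s>0$, let $\nu_{p,s}$ be the conjugate heat measure based at $p$, at time $t-s$. Fix a *centre* $p^s=(x_s,t-s)$, that is, a point where Perelman's reduced distance satisfies $\ell_p\le n/2$.

**(F1)** [Pe, §11], [KL]. We have $|\nabla^j\mathrm{Rm}|\le C_jR^{1+j/2}$ and $\partial_tR\ge0$. Hence $|\nabla\rho|+|\partial_t\rho^2|\le C$. Curvature rescalings subconverge to complete flows, which are $\kappa$-solutions except that their curvature may be unbounded. A limit that is a cylinder up to some time remains one, by these bounds and uniqueness [CZ].

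**(F2)** [Pe, §7]. We have $|\nabla\ell_p|^2+|\partial_s\ell_p|+R\le C\ell_p/s$. Consequently, if $\rho(y,t)\ge b$ and $t\le-b^2$, then
$$R(y',t)\le Cb^{-2}\big(1+b^{-2}d_t(y,y')^2\big).$$
To see this, take $p=(y,t+cb^2)$, for which $\ell_p(y,t)\le C$.

**(F3)** Put $\lambda_p(y,t-s)=s^{-1}\int d_{t-s}(y,\cdot)^2\,d\nu_{p,s}$. Then
$$\Big|\sqrt{\lambda_p}-\frac{d(\cdot,p^s)}{\sqrt s}\Big|\le C,\qquad sR\le C(1+\lambda_p),\qquad\int e^{c_0\lambda_p}d\nu_{p,s}\le C,$$
$$|\nabla\lambda_p|^2\le4\lambda_p/s,\qquad \Box\lambda_p\ge(\lambda_p-C)/s\quad\text{(in the viscosity sense)}.$$
Suppose $p'$ is earlier than $p$ and has distance $D$ from the centre of $p$ in its own time slice. Then in each earlier slice $t-s$, the centres of $p$ and $p'$ have distance at most $D+C\sqrt s$.

These facts follow from (F2), variance monotonicity and Gaussian concentration [Ba, §3], and Perelman's bound $\nu_{p,s}\ge(4\pi s)^{-n/2}e^{-\ell_p}\mathrm{vol}$. The last bound gives a definite mass to every $\sqrt s$-ball on which $\ell_p$ is bounded.

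**(F4)** We have $d_t(x,x_s)\le C\sqrt s$, and hence $|\rho(p^s)-\rho(p)|\le C\sqrt s$. Indeed, the metric decreases in time, so Cauchy–Schwarz bounds the $g(t)$-length of a minimizing $\mathcal L$-geodesic.

**(F5)** A $1$-Lipschitz caloric function satisfies $v(p)=\int v\,d\nu_{p,s}=v(p^s)+O(\sqrt s)$. If it is defined for $t\ge t_0$, then $|\nabla^2v|\le C(R^{1/2}+(t-t_0)^{-1/2})$.

Fix $\gamma=1/(10m)$ and $\alpha=\min(c_0,1)/100$. A function or tensor on $\mathcal C\cap\{t\le-1\}$ has *order $b$* if it is bounded by $C|t|^be^{|z|^2/(8|t|)}$.

**Lemma 2.1.** *On $\mathcal C\cap\{t\le-1\}$:*

1. *A nonnegative subcaloric function of negative order vanishes.*
2. *A caloric function of order $\frac12+2\gamma$ is an affine function of $z$.*
3. *A solution of order $-\frac12+2\gamma$ equals $(w+c\cdot z)\operatorname{Ric}$ for constants $w\in\mathbb R$ and $c\in\mathbb R^k$.*

*Proof.* For (1), integrate against the heat kernel from time $t_0\to-\infty$.

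For (2), expand in spherical harmonics. A coefficient of degree $l$, multiplied by $|t|^{-l(l+m-1)/(2m-2)}$, is caloric on $\mathbb R^k$. For $l\ge1$ this product has negative order, so it vanishes. For $l=0$, the heat kernel formula bounds the second $z$-derivatives by $C|t_0|^{-1/2+2\gamma}\to0$.

For (3), write $h=\varphi\operatorname{Ric}+h^\perp$ with $h^\perp\perp\operatorname{Ric}$. Then $\varphi$ is caloric and $h^\perp$ is a solution. Since $\langle\mathrm{Rm}(h^\perp),h^\perp\rangle\le0$, the function $|h^\perp|$ is subcaloric. Apply (1) and (2). ∎

**Lemma 2.2.** *Let $h$ be a solution for $t\le0$ on a model that is smooth at $t=0$. If $W[h]\le C\rho^{-N}$ for some $N>0$, then $h=0$.*

*Proof.* Put $\vartheta=|\operatorname{Ric}|^2/R$. We claim that $\langle\mathrm{Rm}(h),h\rangle\le\vartheta|h|^2$.

On the rotationally symmetric $(m+1)$-dimensional factor, let $a\ge0$ be the radial sectional curvature, and let $b>0$ be $m-1$ times the spherical one. The only positive eigenvalue of $h\mapsto\mathrm{Rm}(h)$ occurs on rotationally invariant tensors, and it solves $X(X-b)=ma^2$. Since $R=m(2a+b)$ and $|\operatorname{Ric}|^2=m^2a^2+m(a+b)^2$,
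$$\vartheta-b=\frac{(m+1)a^2}{2a+b},\qquad\vartheta\ge\frac R{m+1}.$$
So $\vartheta(\vartheta-b)\ge ma^2$, which proves the claim.

As $\Box R=2\vartheta R$, we get $\Box W\le2\langle\nabla W,\nabla\log R\rangle$ where $W>0$. Suppose $\sup W>0$. A maximizing sequence has $R$ bounded below. Using Euclidean translations and the self-similarity of the Bryant soliton, we may pass to a limit in which the supremum is attained. By the strong maximum principle, $W$ is then constant in the past. This contradicts $W\le C\rho^{-N}$. ∎

## 3. The linear and quadratic modes

Fix a base point $p$ and a caloric map $u$ into $\mathbb R^k$ that is $1$-Lipschitz at each time. We assume that $u$ is defined for times $\ge t(p)-2T$, where $T\le\infty$. Finite $T$ is needed only in Proposition 4.1. A prime denotes $d/d\sigma$, where $\sigma=\log s$. Put
$$G(s)=\int(k-|\nabla u|^2)\,d\nu_{p,s}\ge0,\qquad\text{so that}\qquad G'=-2s\int|\nabla^2u|^2d\nu_{p,s}.$$
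A scale $s$ is *$\delta$-cylindrical* if $G(s)\le\delta$ and $(M,s^{-1}g(t(p)+st),p^s)_{t\le-1}$ is $\delta$-close to $\mathcal C$ in the pointed smooth sense.

For a solution $h$, put $\varphi=\langle h,\operatorname{Ric}\rangle/|\operatorname{Ric}|^2$ and
$$w[h](s)=\int\varphi\,d\nu_{p,s},\qquad c_b[h](s)=\int\langle\nabla\varphi,\nabla u_b\rangle\,d\nu_{p,s}.$$
Let $w\in\mathbb R^k$ have entries $w_a=w[\nabla^2u_a]$, and let $Q$ be the matrix with rows $c[\nabla^2u_a]$. Put $\mu=|w|/\sqrt s$, and let $q$ be the operator norm of $Q$. Finally, define
$$\varepsilon_0(s)=\sup_{M\times\{t(p)-s\}}e^{-\alpha\lambda_p}\max\big(s^{3/2}|\nabla\mathrm{Rm}|,\ s^{1/2}|\nabla^2u|\big),$$
$$\iota(s)=(s/T)^\gamma,\qquad\varepsilon(s)=\max\Big(\iota(s),\ \sup_{s\le\bar s\le T}(s/\bar s)^{2\gamma}\varepsilon_0(\bar s)\Big).$$
By (F1), (F3) and (F5), $\varepsilon_0\le C$. Also $\varepsilon(\bar s)\le(\bar s/s)^{2\gamma}\varepsilon(s)$ for $\bar s\ge s$.

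A *cylindrical sequence* is a sequence of data $(p,u,s,T)$ such that $T/s\to\infty$ and all scales in $[s,T]$ are $o(1)$-cylindrical. Rescale so that $t(p)=0$ and $s=1$. The flows then converge to $\mathcal C$. Since $G\to0$, the maps $u-u(p)$ converge to a Euclidean coordinate $z$. In the limit $\lambda_p\le2|z|^2/|t|+C$, by (F3) and (F5). Moreover $\varepsilon\to0$. Below, *locally* means smoothly on compact subsets of $\{t\le-1\}$.

**Lemma 3.1.** *In a cylindrical sequence, rescaled so that $s=1$, let $h$ be solutions with $|h|\le E|t|^{-1/2+2\gamma}e^{\alpha\lambda_p}$ for $-T\le t\le-1$. Then, with all moments evaluated at $s=1$:*

1. *$|w[h]|+|c[h]|\le CE$, and locally $h=(w[h]+c[h]\cdot z)\operatorname{Ric}+o(E)$.*
2. *Locally at $t=-1$, we have $\langle\nabla u_a,\nabla H\rangle=(w+Qz)_a+o(\varepsilon)$ and $\operatorname{Ric}(\nabla u_a,\nabla u_b)=-RQ_{ab}+o(\varepsilon)$.*
3. *$|w[h]'|\le C\varepsilon E$ and $c[h]'=2c[h]Q+o(\varepsilon E)$.*
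4. *$\int|\Box H+1|\,d\nu_{p,1}\le C\varepsilon$.*

*Proof.* At $t=-1$, both $R$ and $1/R$ are at most $C(1+\lambda_p)$. The tensors $h$, $\nabla\mathrm{Rm}$ and $\nabla^2u$ solve linear equations of the form $\Box Z=\mathrm{Rm}*Z$. Interior estimates at scale $\min(\rho,1)$, together with (F3), give
$$|\nabla^jh|\le C_jEe^{2\alpha\lambda_p},\qquad|\nabla^{j+1}\mathrm{Rm}|+|\nabla^{j+2}u|\le C_j\varepsilon e^{2\alpha\lambda_p}.\tag{3.1}$$
So dominated convergence applies to the integrals below. Lemma 2.1(3), applied to $\lim h/E$, proves (1).

For (2), note that the derivative of a curvature scalar along $\nabla u_a$ is its linearization at $\mathcal L_{\nabla u_a}g=2\nabla^2u_a$. By (1), up to $o(\varepsilon)$ this variation multiplies the sphere metric by $1+(w+Qz)_a$. The factor is affine in $z$, so to first order it only rescales the curvature. This gives the first formula in (2), and also
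$$\langle\nabla u_a,\nabla\log|\operatorname{Ric}|^2\rangle=-2(w+Qz)_a+o(\varepsilon).\tag{3.2}$$
The second formula follows from (1) and $\operatorname{Ric}(\nabla u_a)=\operatorname{div}\nabla^2u_a-\nabla\Delta u_a$.

Next, let $P$ be the projection onto $\ker du$, let $I_P$ be the identity of $\Lambda^2\ker du$, and put $K=R/(m(m-1))$. The Ricci identity bounds $\mathrm{Rm}(\nabla u_a,\cdot,\cdot,\cdot)$ by $C|\nabla^3u|$. So locally
$$\mathrm{Rm}=KI_P+Y+O(|\nabla^3u|),\tag{3.3}$$
where $Y\to0$ is a curvature tensor on $\ker du$ with zero scalar curvature. The Ricci identity for $\nabla^2\mathrm{Rm}$ shows that the action of $\mathfrak{so}(m)$ on $Y$ is $O(|\nabla^2\mathrm{Rm}|+|\nabla^3u|+|Y|^2)$. No nonzero tensor of this kind is $\mathfrak{so}(m)$-invariant, so $Y=O(\varepsilon)$.

Hence the component of $\mathrm{Rm}(\operatorname{Ric})$ orthogonal to $\operatorname{Ric}$, and the function $m|\operatorname{Ric}|^2/R^2-1$, are $O(\varepsilon)$ at $p^1$. Integrating (3.1) along geodesics bounds both by $C\varepsilon e^{3\alpha\lambda_p}$ everywhere. Since $\Box H=-m|\operatorname{Ric}|^2/R^2-m|\nabla R|^2/R^3$, this proves (4).

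For (3), put $h^\perp=h-\varphi\operatorname{Ric}$. The quotient rule gives
$$\Box\varphi=\langle\nabla\varphi,\nabla\log|\operatorname{Ric}|^2\rangle+\frac{4\langle h^\perp,\mathrm{Rm}(\operatorname{Ric})\rangle-2\langle\nabla h^\perp,\nabla\operatorname{Ric}\rangle}{|\operatorname{Ric}|^2}.$$
Thus $|\Box\varphi|+|\nabla\Box\varphi|\le C\varepsilon Ee^{6\alpha\lambda_p}$, which bounds $w[h]'=-\int\Box\varphi\,d\nu$. Locally $h^\perp=o(E)$ and $\nabla^2\varphi=o(E)$. So (3.2) gives
$$\Box\varphi=-2c[h]\cdot(w+Qz)+o(\varepsilon E).$$
Insert this into the identity
$$c_b[h]'=-\int\big(\langle\nabla\Box\varphi,\nabla u_b\rangle-2\langle\nabla^2\varphi,\nabla^2u_b\rangle\big)d\nu.\qquad∎$$

**Proposition 3.2.** *There is $C$ such that for every $\eta>0$ some $\delta>0$ has the following property. If $s\le\delta T$ and all scales in $[s,T]$ are $\delta$-cylindrical, then $\varepsilon\le\eta$, the matrix $Q$ is within $\eta\varepsilon$ of a symmetric nonpositive matrix, and*
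$$C^{-1}(\mu+q)\le\varepsilon\le C(\mu+q+\iota),$$
$$|w'|\le C\varepsilon^2\sqrt s,\qquad|Q'-2Q^2|\le\eta\varepsilon^2,\qquad|G'|\le C\varepsilon^2 .$$
*In particular, for small $\eta$,*
$$\mu'\le-\tfrac12\mu+C\varepsilon^2,\qquad(\mu^2)'\le-\tfrac12\mu^2+C(q+\iota)^4.\tag{3.4}$$

*Proof.* Everything except the upper bound $\varepsilon\le C(\mu+q+\iota)$ follows from the definitions and Lemma 3.1 with $h=\nabla^2u_a$ and $E=\varepsilon$. Suppose that $\varepsilon>0$ and $\mu+q+\iota=o(\varepsilon)$ along a cylindrical sequence.

*Step 1: we may assume $\varepsilon(s)=\varepsilon_0(s)$.* Choose $\bar s$ with $\varepsilon(s)=(s/\bar s)^{2\gamma}\varepsilon_0(\bar s)$. Then $\varepsilon(\bar s)=\varepsilon_0(\bar s)$. Since $\varepsilon\ge\iota$, we have $\bar s/s\le C(T/s)^{1/2}$, so $T/\bar s\to\infty$. Integrating $(\mu+q)'\le C\varepsilon^2$ gives
$$(\mu+q)(\bar s)\le(\mu+q)(s)+o(1)(\bar s/s)^{2\gamma}\varepsilon(s)=o(\varepsilon(\bar s)).$$
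Replace $s$ by $\bar s$ and rescale to $s=1$. The supremum defining $\varepsilon_0(1)$ is attained at a point $y_*$, by $v=|\nabla\mathrm{Rm}|$ or by $v=|\nabla^2u|$.

*Step 2: $D=d(y_*,p^1)$ stays bounded.* Put $\lambda_*=\lambda_p(y_*)$. For a fixed exponent $b$, the function $\log v+b\log|t|-\alpha\lambda_p$ attains its maximum over $[-T,-1]$ at $(y_*,-1)$. Since $\Box v\le CRv$, (F3) gives
$$\alpha(\lambda_*-C)\le CR(y_*)+4\alpha^2\lambda_*+C.$$
So if $D\to\infty$, then $R(y_*)\ge cD^2$.

Fix a small $\beta>0$. On a minimizing geodesic from $p^1$ to $y_*$, let $y$ be the point at distance $\beta D$ from $y_*$. Between $p^1$ and $y$,
$$|\nabla\mathrm{Rm}|\le v(y_*)e^{-\alpha(\lambda_*-\lambda_p)}\le CD^3e^{-\alpha\beta D^2}.$$
Hence $R(y)\le C$, with $C$ independent of $\beta$. Now (F2) gives $R(y_*)\le C(1+\beta^2D^2)$, which is a contradiction for small $\beta$.

*Step 3.* By Lemma 3.1(1), $\nabla^2u=o(\varepsilon)$ locally. We show that $\nabla\mathrm{Rm}=o(\varepsilon)$ locally too. This contradicts Step 2, because $v(y_*)\ge\varepsilon$.

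The derivatives of $P$ and the error in (3.3) are now $o(\varepsilon)$. The limit $\hat Y$ of $Y/\varepsilon$ has order $-1+2\gamma$. Linearize $\Box\mathrm{Rm}=2(\mathrm{Rm}^2+\mathrm{Rm}^\#)$. By [BW, Lemma 2.1], $Y+Y\#I=\frac{m-2}2Y_0$, where $Y_0$ is the traceless Ricci part of $Y$. So
$$\Box\hat Y=2(m-2)K\hat Y_0,\qquad K=\frac1{2(m-1)|t|}.$$
Thus $|t|^{(m-2)/(m-1)}|\hat Y|$ is subcaloric and has negative order, so $\hat Y=0$. Therefore $\nabla\mathrm{Rm}=dK\otimes I_P+o(\varepsilon)$. If $m\ge3$, the second Bianchi identity gives $dK=o(\varepsilon)$, and we are done.

If $m=2$, the Bianchi identity gives this only in the flat directions. So $dR/\varepsilon\to d\psi$, where $\psi(\cdot,t)$ is a mean-zero function on $S^2$. It satisfies $\Box\psi=2\psi/|t|$ and $|\psi|\le C|t|^{-1+2\gamma}$. Its component of degree $l$ is proportional to $|t|^{l(l+1)/2-2}$, so only $l=1$ can occur.

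The fibres of $u$ through $p^1$ converge to a round sphere, and their Gauss curvature is $R/2+o(\varepsilon)$ in $C^1$. By uniformization, each conformal field $X$ of the round sphere is a limit of conformal fields of the fibres. The Kazdan–Warner identity [BE] says that the derivative of the Gauss curvature along a conformal field has integral zero. Hence $\int X(\psi)=0$. Taking $X=\nabla\psi$ gives $\psi=0$. ∎

## 4. Caloric coordinates

Fix $o=(x_0,0)$ and put $o^0=o$. Subscripts on $w,Q,G$ indicate the base point.

**Proposition 4.1.** *There is an ancient $1$-Lipschitz caloric map $u$ into $\mathbb R^k$ with $u(o)=0$ and $G_o(s)\to0$ as $s\to\infty$.*

*Proof.* For large $T$, use the cylindrical chart at time $-2T$ to choose a compactly supported $1$-Lipschitz map whose rescaling by $\sqrt T$ converges to $z$. Evolve it by the heat equation, which preserves the Lipschitz bound. By uniqueness, the rescaled maps converge to $z$ for $-2\le t<0$. So $G(T_1)\to0$ for some $T_1=o(T)$.

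We claim that for each small $\delta$ there is $s_\delta$ with $G(s_\delta)\le\delta$ for all large $T$. Otherwise there is a sequence with $G(s)=\delta$, $s\to\infty$ and $s<T_1$. All scales in $[s,T]$ are then $\delta$-cylindrical.

Every blow-down of $u$ at these scales is affine, by the first paragraph or by Lemma 2.1(2). So $\varepsilon\to0$ uniformly on $[s,T_1]$. On this interval, Proposition 3.2 and (3.4) give
$$(\operatorname{tr}Q-4\mu^2)'\ge\tfrac12(q^2+\mu^2)-\iota^2.$$
Hence $\int\varepsilon^2d\sigma\to0$ there, and $G(s)\le G(T_1)+o(1)\to0$. This contradiction proves the claim. Now subtract $u(o)$ and let $T\to\infty$. ∎

From now on $u$ is this map, so $T=\infty$ and $\iota=0$. Put
$$\varrho=(1+|t|+|u|^2)^{1/2}.$$

**Lemma 4.2.** *At time $-\tau$ we have $d(p,o^\tau)\le C\varrho(p)$. Hence $u$ is proper, $\rho\le C\varrho$, and $\varrho^2\asymp\tau(1+\lambda_o)$ for $\tau\ge1$. If $p,p'$ lie at time $-\tau\le-1$, with $\varrho(p),\varrho(p')\le CD$ and $D^2/\tau\to\infty$, then $d(p,p')=|u(p)-u(p')|+o(D)$.*

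*Proof.* Let $p,p'$ be within distance $D$ of $o^\tau$. Fix $\beta>0$ and put $s=\tau+\beta^2D^2$. By (F3), the centres $p^s$ and $p'^s$ stay in a compact part of the blow-down at time $-\tau-s$. On that blow-down $u$ converges to $z$. So for $D\ge D_0(\beta)$, (F4) and (F5) give
$$d(p,p')\le d(p^s,p'^s)+C\sqrt s\le|u(p)-u(p')|+C(\sqrt\tau+\beta D),$$
with $C$ independent of $\beta$. Taking $p'=o^\tau$, $D=d(p,o^\tau)$ and $\beta$ small proves the first claim. Letting $\beta\to0$ proves the last. ∎

Assume from now on that the flow is not a model.

**Proposition 4.3.** *For the base point $o$, we have $\mu=o(q)$ and $q=(1+o(1))/(2\sigma)$. Each eigenvalue of $B=-\sigma(Q+Q^{\mathsf T})$ converges to $0$ or $1$.*

*Proof.* Suppose $\mu\ge q$ for all large $\sigma$. Then (3.4) gives $\varepsilon\le Cs^{-1/4}$, and the flow is a model by Theorem BL. So $\mu<q$ at some large $\sigma$. As long as this holds, $(\mu/q)'\le-\frac12\mu/q+Cq$. Hence the inequality persists and $\mu/q\to0$.

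It follows that $Q'=2Q^2+o(q^2)$, and that $Q$ is symmetric and nonpositive up to $o(q)$. The equation for the lowest eigenvalue of its symmetric part gives $q=(1+o(1))/(2\sigma)$. Therefore
$$\frac{dB}{d\log\sigma}=B-B^2+o(1).\tag{4.1}$$
The ordered eigenvalues of $B$ satisfy the same equation almost everywhere and lie in $[-o(1),1+o(1)]$. So each tends to $0$ or $1$. ∎

Let $r\ge1$ be the number of eigenvalues that tend to $1$.

By Lemma 3.1(4), $\int H\,d\nu_{o,\tau}=\tau+O(\tau/\log\tau)$. By (3.1), $|H-\tau|\le C\tau e^{3\alpha\lambda_o}/\log\tau$. Starting on the central fibre and integrating Lemma 3.1(2) in the flat directions gives
$$H=\tau+\tfrac12\langle Q_o(\tau)u,u\rangle+O(\tau/\log\tau)\tag{4.2}$$
along any sequence at times $-\tau\to-\infty$ with $\lambda_o$ bounded. For large $\tau$, the implied constant does not depend on the bound for $\lambda_o$.

**Lemma 4.4.** *Let $p$ lie at time $-\tau$, and let $s\to\infty$ with $\varrho(p)^2/s$ bounded. Put $\bar Q=Q_o(\tau+s)$. Then $G_p(s)\to0$ and*
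$$Q_p(s)=\bar Q+o(1/\log s),\qquad w_p(s)=\bar Qu(p)+o(\sqrt s/\log s),$$
$$\int H\,d\nu_{p,s}=\tau+s+\tfrac12\langle\bar Qu(p),u(p)\rangle+O\Big(\frac{\tau+s}{\log s}\Big).$$
*The last implied constant does not depend on the sequence. Given $\delta$, the scale $s$ is eventually $\delta$-cylindrical for $p$ if $\tau/s$ is small enough.*

*Proof.* By (F3) and Lemma 4.2, $p^s$ stays in a compact part of the blow-down based at $o$. This gives $G_p(s)\to0$ and the last claim. For the three formulas, integrate the local expansions in Lemma 3.1(1) and (4.2) against $\nu_{p,s}$. Dominated convergence applies by (3.1) and (F3). Then use $\int u\,d\nu_{p,s}=u(p)$ and $\int|u-u(p)|^2d\nu_{p,s}\le Cs$. ∎

## 5. Blow-up limits

Put $\theta=1/100$. A sequence of points is *admissible* if $\varrho\to\infty$ and $\liminf\log\rho/\log\varrho\ge\theta$.

Fix $\eta\ll\theta$ and the corresponding $\delta$ from Proposition 3.2. Let $s_*(p)$ be the infimum of those $s$ for which all scales $\ge s$ are $\delta$-cylindrical for $p$. By (F4) and Lemma 4.4, there is a constant $\Lambda$ such that, for large $\varrho$,
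$$c\rho(p)^2\le s_*\le s_1:=\Lambda\varrho(p)^2.$$
Put $\sigma_1=\log s_1$.

**Lemma 5.1.** *Along an admissible sequence, uniformly for $s\ge s_*$,*
$$q\le4\mu^2+\frac C{\sigma_1},\qquad G\le C\mu^2+o(1),\qquad\mu'\le-\frac\mu4+\frac C{\sigma_1^2},\qquad|w'|\le C\mu|w|+\frac{C\sqrt s}{\sigma_1^2}.$$

*Proof.* For $s\ge s_1$, Lemma 4.4 gives $q\le(1+o(1))/(2\sigma)$ and $G=o(1)$. Put $y=q-4\mu^2$. Where $y>0$, Proposition 3.2 and (3.4) give
$$-y'\le(2+C\eta)q^2-\mu^2\le(2+C\eta)y^2.$$
Admissibility implies $\log s_*\ge(\theta-o(1))\sigma_1$. By ODE comparison, wherever $y>0$ on $[s_*,s_1]$,
$$1/y\ge(2-o(1))\sigma_1-(2+C\eta)(1-\theta+o(1))\sigma_1\ge\theta\sigma_1.$$
This proves the first estimate. The last two then follow from Proposition 3.2. They imply $\int_\sigma^{\sigma_1}\varepsilon^2\le C\mu(\sigma)^2+o(1)$, which gives the second. ∎

The lemma has the following consequence.

**(∗)** *If $s\ge s_*$ and $\mu(s)\to0$, then the flows rescaled by $s$ converge to a cylinder, on which $u$ becomes a Euclidean coordinate. If $s/s_*\to\infty$, then $\mu(s)\to0$ and this cylinder is $\mathcal C$.*

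Indeed, for $t\le-1$ the limit splits off $\mathbb R^k$, is locally symmetric, and is $\delta$-close to $\mathcal C$. So it is a cylinder. If $s/s_*\to\infty$, its singular time is $0$ by (F4).

**Proposition 5.2.** *Along an admissible sequence, $s_*\asymp\rho(p)^2$, and the curvature rescalings at $p$ subconverge to a model. The model is a cylinder if and only if $\mu(s_*)\to0$.*

By a diagonal argument, the constants in $s_*\asymp\rho^2$ do not depend on the sequence.

*Proof.* Rescale so that $s_*=1$ and $t(p)=0$. By (F2), the flows based at $p^1$ converge for $t<0$ to a complete flow $X$. The centres, the map $u-u(p)$ and the moments converge too. For $s\ge1$, Lemma 5.1 gives in the limit
$$q\le4\mu^2,\qquad\varepsilon\le C\mu,\qquad\mu'\le-\mu/4,\qquad|w'|\le C\mu|w|.$$
So $\omega=\lim_{s\to\infty}|w(s)|$ exists, and
$$C^{-1}\mu(1)\le\omega\le C\mu(1).\tag{5.1}$$

By (∗) and (F3), the blow-down of $X$ is $\mathcal C$. By Lemma 3.1(1), $\omega$ is the limit of $|\nabla^2u|/|\operatorname{Ric}|$ on compact parts of this blow-down. So $\omega$ does not depend on the base point. If $X$ is a cylinder, then $u$ is affine and $\omega=0$. Together with (∗), this shows that $X$ is a cylinder if and only if $\mu(1)=0$.

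*Case 1: every time slice of $X$ has bounded curvature.* Since $\varepsilon\le Cs^{-1/4}$, Theorem BL shows that $X$ is a model. It is not $\mathcal C$ itself. Otherwise all scales in $[\frac12,2]$ would eventually be $\delta$-cylindrical, contrary to the definition of $s_*$. So the curvature of $X$ is bounded up to time $0$. Applying (F4) with small $s$ gives $\rho(p)\ge c$. The proposition follows in this case.

*Case 2: some slice has unbounded curvature.* We show that this cannot occur. Among all limits $X$ of admissible sequences and all such slices, choose a slice $X_{t_0}=N\times\mathbb R^i$ with $i$ maximal. By the strong maximum principle, the splitting holds for $t\le t_0$. Since $X$ is not a cylinder, $\omega>0$.

Choose $p_l\in N\times\{0\}$ at time $t_0$ with $\rho(p_l)\to0$. Each $p_l$ is the limit of a sequence in $M$. That sequence is admissible, because $c\rho(p)^2\le s_*\le\Lambda\varrho(p)^2$. Let $s_l$ be the limit of its scales $s_*$, measured in the units of $X$. It is finite by (∗) and (F3). Let $\mu_l$ be the limit of the corresponding values $\mu(s_*)$. Then (5.1) gives $\mu_l\sqrt{s_l}\asymp\omega$. In particular $s_l\ge c>0$.

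Take an admissible diagonal sequence, with limit $X'$. There are two possibilities.

* If $s_l\to\infty$, then $\mu_l\to0$ and $X'$ is a cylinder.
* If $s_l$ stays bounded, then by (F4), $X'$ is a limit of $X$ at a fixed scale along points tending to infinity in $N$. By Toponogov's theorem, each of its slices splits off $\mathbb R^{i+1}$. So each slice has bounded curvature, by the maximality of $i$.

Either way Case 1 applies to the diagonal sequence. It gives $\rho(p_l)^2\ge cs_l\ge c'>0$, a contradiction. ∎

## 6. The rank

In this section all moments are based at $o$.

**Lemma 6.1.** *Let $p_j$ be admissible, let $N>0$, and let $h_j$ be solutions with $h_j(p_j)\ne0$. Suppose that $W[h_j]\rho^N\le C\,(W[h_j]\rho^N)(p_j)$ at all points not later than $p_j$ at which $\frac12\le\varrho/\varrho(p_j)\le2$. Then $\varrho(p_j)^2/|t(p_j)|$ is bounded.*

*Proof.* Suppose $\rho/\varrho\to0$ at $p_j$. Then $\varrho/\varrho(p_j)\to1$ on backward parabolic neighbourhoods of bounded size in the curvature scale, by (F5). By Proposition 5.2, the normalized $h_j$ converge to a nonzero solution on a model with $W\le C\rho^{-N}$. This contradicts Lemma 2.2. So $\rho\ge c\varrho$ at $p_j$.

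Fix $\beta>0$ and put $s=\beta^2\varrho(p_j)^2$. The centres $p_j^s$ stay in a compact part of the blow-down based at $o$. So (F4) gives
$$\rho(p_j)\le C\big(\sqrt{|t(p_j)|}+\beta\varrho(p_j)\big),$$
with $C$ independent of $\beta$. Choose $\beta$ small. ∎

For a solution $h$, define
$$\|h\|_s=s^{2\gamma}\sup_{t\le-s}W[h]\,(\rho/\varrho)^{40}\varrho^{-1-4\gamma}.$$
By (F3) and Lemma 4.2, Lemma 3.1 applies at scale $s$ with $E=C\|h\|_s$. Also $\|h\|_{\bar s}\le(\bar s/s)^{2\gamma}\|h\|_s$ for $\bar s\ge s$.

**Lemma 6.2.** *Given $C_0$, the following holds for all large $s$. If $h$ is a solution with $W[h]\le C_0\varrho$ on $\{t\le-s\}$, then*
$$\|h\|_s\le C\,\mathfrak m(s)+s^{-10},\qquad\text{where }\ \mathfrak m(s)=|w[h](s)|/\sqrt s+|c[h](s)|.$$

*Proof.* Otherwise there is a sequence with $s\to\infty$, $\|h\|_s>s^{-10}$ and $\mathfrak m(s)=o(\|h\|_s)$. Choose a point $p$, at time $-\tau\le-s$, that attains half of the supremum.

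Points with $\rho\le\varrho^\theta$ contribute at most $Cs^{-19}$ to $\|h\|_s$. So the sequence is admissible, and $\lambda_o(p)$ is bounded by Lemma 6.1. Lemma 3.1(1) gives
$$\|h\|_s\le C(s/\tau)^{2\gamma}\sqrt\tau\,|h|(p)\le C(s/\tau)^{2\gamma}\mathfrak m(\tau)+o(\|h\|_s).$$
Integrating Lemma 3.1(3) gives $\mathfrak m(\tau)\le\mathfrak m(s)+o(1)(\tau/s)^{2\gamma}\|h\|_s$. Together these yield $\|h\|_s=o(\|h\|_s)$, a contradiction. ∎

For $a\in\mathbb R^k$, put $h_a=\nabla^2(a\cdot u)$, $w_a=w[h_a]$ and $c_a=c[h_a]=aQ$. For each fixed $s$, apply Lemma 6.2 to $h_a-w_a(s)\operatorname{Ric}$, whose moments at $s$ are $0$ and $c_a(s)$. Subtracting a constant multiple of $\operatorname{Ric}$ does not change the derivatives of the moments. With Lemma 3.1(3) we obtain, uniformly in $|a|=1$,
$$\|h_a-w_a(s)\operatorname{Ric}\|_s\le CE_a,\qquad|w_a'|\le C\sqrt s\,E_a,\qquad c_a'=2c_aQ+o(E_a/\sigma),\tag{6.1}$$
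where $E_a=|c_a|+s^{-10}$. Define the subspace
$$V=\{a\in\mathbb R^k:\ c_a=O(s^{-10})\}.$$

**Proposition 6.3.** *We have $\dim V=k-r$. If $\Pi$ is the projection onto $V^\perp$, then*
$$Q_o(s)=-\frac{\Pi+o(1)}{2\log s}.\tag{6.2}$$

*Proof.* Since $B\to0$ on $V$, we have $\dim V\le k-r$.

By (6.1), once $|c_a|>s^{-10}$ holds at a large scale, it holds at all larger scales. This happens for every unit $a\in V^\perp$. By compactness, it holds for all these $a$ simultaneously when $s$ is large. So on $V^\perp$,
$$\frac{dc_a}{d\log\sigma}=-c_aB+o(|c_a|).$$
By Proposition 4.3 and (4.1), $B^2=B+o(1)$ and $dB/d\log\sigma=o(1)$. Hence $\chi=|c_aB|^2/|c_a|^2$ satisfies
$$\frac{d\chi}{d\log\sigma}=-2\chi(1-\chi)+o(1),\qquad\frac{d\log|c_a|}{d\log\sigma}=-\chi+o(1).$$

Suppose $\dim V^\perp>r$. At a large scale, choose a unit $a\in V^\perp$ for which $c_a$ is orthogonal to the top $r$ eigenvectors of $B$. Then $\chi$ starts small, so it stays below $\frac12$. This gives $|c_a|\ge c\sigma^{-3/4}$, which contradicts $|c_a|\le q=O(1/\sigma)$. So $\dim V=k-r$, and $B\to\Pi$. ∎

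For $a\in V$, (6.1) shows that $w_a(s)=w_a^\infty+O(s^{-9})$, where $w_a^\infty$ is linear in $a$. Put $\tilde h_a=h_a-w_a^\infty\operatorname{Ric}$. Again by (6.1), $W[\tilde h_a]=O(|t|^{-9})$ wherever $\lambda_o$ is bounded.

**Lemma 6.4.** *For $a\in V$, we have $|\tilde h_a|\le C\rho^{-18}\varrho^{1/5}$ everywhere.*

*Proof.* Put $\Psi=W[\tilde h_a]\rho^{16}\varrho^{-1/5}$. Since $W[\tilde h_a]\le C\rho$, the function $\Psi$ is bounded where $\rho\le\varrho^\theta$, and $\Psi\le C\varrho^{17}$ everywhere.

Suppose $\Psi$ is unbounded. Choose $p_j$ attaining half of the supremum of $\Psi(1+\varrho/j)^{-17}$. Then $\Psi(p_j)\to\infty$, so the sequence is admissible. By Lemma 6.1, $t(p_j)\to-\infty$ and $\lambda_o(p_j)$ is bounded. But then $\Psi(p_j)\le C|t(p_j)|^{-9+8}\to0$. ∎

**Proof of Theorem B(d).** Let $a\in V$ be a unit vector with $w_a^\infty\ge0$, and put $v=a\cdot u$. At time $-\tau$, follow the integral curve of $\nabla v$ from $o^\tau$ for parameter length $\tau^2$. Along it, $\varrho\le C\tau^2$.

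As long as $\rho\ge\frac12\rho(o^\tau)$, Lemma 6.4 gives $|\tilde h_a|\le C\tau^{-8}$ on backward parabolic neighbourhoods of the curve at the curvature scale. We have $\mathcal L_{\nabla v}g+w_a^\infty\partial_tg=2\tilde h_a$. Linearizing the scalar curvature and using interior estimates gives
$$\langle\nabla v,\nabla R\rangle+w_a^\infty\partial_tR=O(\tau^{-8}R).$$
Since $\partial_tR\ge0$, the function $\log R$ increases by at most $C\tau^{-6}$ along the curve. So the lower bound on $\rho$ holds on the whole curve.

Moreover $\nabla^2v\ge-C\tau^{-8}g$ along the curve, and $|\nabla v|(o^\tau)\to1$. So $|\nabla v|\ge1-o(1)$ throughout. The endpoint $x_a$ therefore satisfies
$$d(x_a,o^\tau)\le\tau^2,\qquad v(x_a)-v(o^\tau)\ge(1-o(1))\tau^2.\tag{6.3}$$

Bounded curvature gives $d_{-\tau}-C\tau\le d_0\le d_{-\tau}$ [Pe, Lemma 8.3]. If $M$ is compact, this is incompatible with (6.3). So $V=0$ and $r=k$.

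If $\dim V\ge2$, choose a unit $a\in V$ with $w_a^\infty=0$, and apply (6.3) to $\pm a$. Using (F4), we get
$$d_0(x_0,x_{\pm a})\le(1+o(1))\tau^2,\qquad d_0(x_a,x_{-a})\ge(2-o(1))\tau^2.$$
The comparison angle at $x_0$ tends to $\pi$. By Toponogov's theorem, minimizing geodesics from $x_0$ to $x_{\pm a}$ converge to two rays that form a line. ∎

## 7. Proof of Theorem B(a)–(c)

Consider a sequence $p=(x,-\tau)$ with $\tau\to\infty$ and $|u(p)|\le A\sqrt{\tau L}$. Constants may now depend on $A$, and moments are based at $p$. By (F3) and Lemma 4.2, $R(p)\le CL/\tau$. So the sequence is admissible, and $\sigma_1\asymp L$.

**Transport from the centre.** Let $D$ satisfy $\varrho(p)\le CD$, $D^2/\tau\to\infty$ and $D^2\le C\tau L$. Fix $\beta\in(0,1)$ and put $s_2=\beta^2D^2$. By Lemma 4.4, eventually $s_*\le s_2$. Since $\beta$ is arbitrary, $s_*=o(D^2)$. The same lemma and (6.2) give
$$w(s_2)=-\frac{\Pi u(p)}{2L}+o\Big(\frac DL\Big),\qquad\int H\,d\nu_{p,s_2}-s_2=\tau-\frac{|\Pi u(p)|^2}{4L}+O\Big(\frac{\beta^2D^2}L\Big).$$

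By Lemma 5.1, $\int_\sigma^{\log s_2}\mu\le4\mu(\sigma)+o(1)$. Gronwall's inequality then gives
$$\Big|w(s)+\frac{\Pi u(p)}{2L}\Big|\le\big(C\mu(s)+o(1)\big)\frac DL\qquad(s_*\le s\le s_2).\tag{7.1}$$
In particular, $|w|\le CD/L$ and $\varepsilon\le CD/(L\sqrt s)$ on this interval, with $C$ independent of $\beta$.

By Lemma 3.1(4), the quantity $\int H\,d\nu_{p,s}-s$ varies on $[s_*,s_2]$ by at most $C\int\varepsilon\,ds\le C\beta D^2/L$. Letting $\beta\to0$, we obtain
$$\int H\,d\nu_{p,s}-s=\tau-\frac{|\Pi u(p)|^2}{4L}+o\Big(\frac{D^2}L\Big)\qquad\text{whenever }s_*\le s=o(D^2).\tag{7.2}$$

**A first profile.** Take $D^2=\tau L$. Then $\mu(s_*)^2\le C\tau R(p)/L$. So if $\tau R(p)/L\to0$, the limit at $p$ is a cylinder by Proposition 5.2.

The function $\Box H$ is bounded, and it equals $-1$ on cylinders. So $\int H\,d\nu_{p,s_*}-s_*-H(p)$ is always $O(s_*)$, and it is $o(s_*)$ when the limit is a cylinder. In the remaining case $s_*\le C\tau/L$. Since $s_*\asymp H(p)$, (7.2) yields
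$$H(p)=\tau-\frac{|\Pi u(p)|^2}{4L}+o(\tau).\tag{7.3}$$

**Proof of (b).** If $|u(p)|^2\asymp\tau L$, use (7.3). If $|u(p)|^2=O(\tau)$, use (4.2) and (6.2).

In the remaining case $\tau\ll|u(p)|^2\ll\tau L$. By (7.3), the flows rescaled by $\tau$ and based at $p$ converge to $\mathcal C$. Put $\hat p=(x,-b\tau)$ and $s=(1-b)\tau$, where $b>0$ is small and fixed. Then $s_*(\hat p)\le Cb\tau\le s$. Also $\lambda_{\hat p}(p)$ is bounded, and $u(\hat p)=u(p)+O(\sqrt\tau)$.

Take $D=|u(p)|$. By (3.1),
$$H(p)-\int H\,d\nu_{\hat p,s}=O(\tau\varepsilon_{\hat p}(s))=O(D\sqrt\tau/L)=o(D^2/L).$$
Now (7.2) for $\hat p$ proves (b).

**The limits in (c).** It remains to treat the case $\tau R(p)/L\ge c$. Then (7.3) gives $|\Pi u(p)|=(2+o(1))\sqrt{\tau L}$. Rescale lengths by $\sqrt{\tau/L}\asymp\rho(p)$. By (7.1), the limiting model has $\lim_{s\to\infty}|w(s)|=1$. So it is not a cylinder. It is therefore $\mathrm{Bry}^{m+1}\times\mathbb R^{k-1}$, with some tip curvature $R_0$.

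Let $f_0$ be the Bryant potential. The gradient $\nabla H$ is parallel to $\nabla f_0$. At infinity, $|\nabla f_0|^2\to R_0$ and $\langle\nabla f_0,\nabla H\rangle=-\partial_tH\to1$. So $|\nabla H|\to R_0^{-1/2}$.

Along the centres, the $\nabla u_a$ become an orthonormal basis of the flat directions, which include the direction of $\nabla f_0$. So Lemma 3.1(2) gives $|\nabla H|\to\lim|w|=1$. Hence $R_0=1$. In particular, $R\le(1+o(1))L/\tau$ throughout the region.

**Proof of (a).** The distance formula is Lemma 4.2. By (7.3), the image of $u/\sqrt{\tau L}$ lies in $\{|\Pi\xi|\le2+o(1)\}$.

Fix $\beta>0$, and consider the convex set $\{|\Pi\xi|<2-\beta,\ |\xi|<A\}$. Over it, (7.3) gives $R\le C/\tau$. So $du$ is surjective there for large $\tau$, by (∗). Since $u$ is proper, its image in this set is open, closed and nonempty. So the image contains the whole set.

**Existence of tips.** Let $|\Pi\xi|=2$. Minimize $|u/\sqrt{\tau L}-(\xi+\Pi\xi)|$ over $M$. By (a), $u/\sqrt{\tau L}\to\xi$ at the minimizers. At these points $du$ is not surjective. By Proposition 5.2 and (∗), the limit there is not a cylinder. This completes the proof of Theorem B. ∎

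**Proof of Corollary C.** By (d), $\Pi$ is the identity. By (a), the set $\{|u|\le3\sqrt{\tau L}\}$ is open and closed for large $\tau$, so it is all of $M$. Now apply (a) and (c). ∎

## 8. Proof of Theorem A

Let $\Phi_t$ be the flow of $-\nabla f$, and put $g(t)=\Phi_t^*g$. Since $\operatorname{Ric}>0$ and $k\ge2$, this flow is not a model and contains no line. Adding a constant to $f$ does not affect the statement, so assume $f(x_0)=0$.

**The potential is a coordinate.** The function $v=f\circ\Phi_t+t$ is caloric and satisfies $|\nabla v|^2=1-R$. By Lemma 2.1(2), a blow-down of $v$ equals $a\cdot z$ up to a constant, where $|a|=1$.

The integral $\int|\nabla(v-a\cdot u)|^2d\nu_{o,s}$ is nondecreasing in $s$ and tends to $0$ along a sequence. Hence $v=a\cdot u$. After a rotation, $v=u_k$.

Since $\nabla^2u_k=\operatorname{Ric}$, we have $c[\nabla^2u_k]=0$, so $e_k\in V$. By Theorem B(d), $V=\mathbb Re_k$. Identify $(M,g(-s))$ with $(M,g)$ by $\Phi_{-s}$. Then $\Sigma_s=\{u_k=0\}$. Define $z=(u_1,\dots,u_{k-1})=\Pi u$.

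**The level sets are compact.** For large $s$, Theorem B(a) and its proof show that $\Sigma_s\cap\{|z|\le3\sqrt{s\log s}\}$ is nonempty, compact and open in $\Sigma_s$. So $\Sigma_s$ has a compact component. The level $s$ is regular, since a critical point of $f$ is a global minimum.

Suppose $\Sigma_s$ had another component. Take a shortest geodesic from the compact component to the rest of $\Sigma_s$. It lies in the convex set $\{f\le s\}$, whose boundary is strictly convex. Its second variation along a parallel normal field is therefore negative, which is impossible.

So $\Sigma_s$ is compact and lies in the region where Theorem B applies. The manifold $M$ has one end and $\{f\ge s\}$ is unbounded, so $\{f\le s\}$ is compact. Hence $f$ is proper. Being strictly convex, it has exactly one critical point.

**Statements (b) and (c).** Statement (b), the limits in (c) and the upper bound for $R$ follow from Theorem B.

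For the lower bound on $\max R$, repeat the minimization at the end of Section 7 over $\Sigma_s$. By the Lagrange condition, $du$ is again not surjective at a minimizer. So the limit there is $\mathrm{Bry}^{m+1}\times\mathbb R^{k-1}$. In this limit $f-s$ becomes a Euclidean coordinate, because $|\nabla f|\to1$ and $\rho|\nabla^2f|\to0$. Thus $\Sigma_s$ converges to $\mathrm{Bry}^{m+1}\times\mathbb R^{k-2}$, which contains a tip. This proves (c).

**Statement (a).** For the distance of $M$, this follows from Theorem B(a) and the surjectivity in its proof. It remains to compare with the intrinsic distance of $\Sigma_s$.

A minimizing geodesic between two points of $\Sigma_s$ lies in $\{s-C\sqrt{s\log s}\le f\le s\}$. There $R\le C\log s/s$. Pushing the geodesic onto $\Sigma_s$ along $\nabla f/|\nabla f|^2$ multiplies its length by at most $\exp(Cs^{-1/2}\log^{3/2}s)=1+o(1)$. This proves (a).

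Finally, $R\to0$ gives $|\nabla f|\to1$, and so $f/d\to1$. The last assertions of Theorem A now follow from (a)–(c). ∎
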